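\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}

\newtheorem{mainconj}{Conjecture}
\renewcommand{\themainconj}{\Roman{mainconj}}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\KK}{\mathbb K}
\newcommand{\an}{\mathrm{an}}
\newcommand{\hyb}{\mathrm{hyb}}
\newcommand{\sm}{\mathrm{sm}}
\newcommand{\FS}{\mathrm{FS}}
\newcommand{\ret}{\mathsf r}
\newcommand{\e}{\mathsf e}
\DeclareMathOperator{\trop}{trop}
\DeclareMathOperator{\Log}{Log}
\DeclareMathOperator{\Sk}{Sk}
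\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title{The non-archimedean SYZ fibration of a Calabi--Yau collapse}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove, in every dimension, Conjecture 3 of Kontsevich and Soibelman for polarized
maximal degenerations of Calabi--Yau manifolds with semistable reduction. The whole
Berkovich space maps continuously onto the Gromov--Hausdorff limit of the Ricci-flat
metrics. This map is an affinoid torus fibration exactly over the locus where the limit
metric is smooth, and the two integral affine structures on that locus agree. In
particular, curvature cannot concentrate at a point where the limit metric is smooth.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A maximally degenerating family of Calabi--Yau manifolds should reveal the base of its
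Strominger--Yau--Zaslow fibration in two ways. Its Ricci-flat metrics collapse to a space
of half the dimension. The family also defines a Berkovich space, which carries many torus
fibrations with singularities. Kontsevich and Soibelman \cite{KS} predicted that the
collapse selects one such fibration, and that the two pictures then match completely.

Let $K_0\subset K=\C((t))$ be the field of convergent Laurent series, with $|t|=e^{-1}$,
and let $\Bbbk$ be its algebraic closure. Throughout, $(X,L)$ is a smooth, geometrically
connected, polarized variety of dimension $n$ over $K_0$ with trivial canonical bundle.
We assume that $X$ has a semistable snc model and is \emph{maximally degenerate}, meaning
that the essential skeleton $\Sk(X)\subset X^\an:=X_K^\an$ has dimension $n$. For a small
complex number $t\neq0$ put $s=-\log|t|$. Let $\omega_t$ be the Ricci-flat K\"ahler form on
$X_t$ in the class $c_1(L)/s$, with metric $g_t$ and distance $d_t$.

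Let $B$ be the Gromov--Hausdorff limit. Write $B^\sm$ for the largest open subset on which
$B$ is locally isometric to a smooth Riemannian manifold. Given a continuous map
$f:X^\an\to B$, a point of $B$ is \emph{$f$-smooth} if, over a neighborhood of it, $f$ is
isomorphic to $\trop^{-1}(V)\to V$. Here $V\subset\R^n$ is open and
$\trop=(-\log|z_i|)_i:\mathbb G_m^{n,\an}\to\R^n$.

\begin{mainconj}[{\cite[Conjecture 3]{KS}}]\label{conj}\
\begin{enumerate}[(i)]
\item Sending $P\in X(\Bbbk)$ to the limit of the points $P(t)\in X_t$ gives a well-defined
map, which extends continuously to $f:X^\an\to B$.
\item The set of $f$-smooth points is $B^\sm$.
\item The integral affine structures on $B^\sm$ given by $f$ and by the collapse coincide.
\end{enumerate}
\end{mainconj}

\begin{mainthm}\label{thmA}
Conjecture \ref{conj} holds for every $(X,L)$ as above.
\end{mainthm}

\begin{rmk}
Semistability can always be achieved by a finite base change, and some such hypothesis is
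needed. For an elliptic curve of type $I_m^*$ with $m\ge1$, the space $X^\an$ is a tree
while $B$ is a circle. Kontsevich and Soibelman state Conjecture \ref{conj} after their
Conjecture 1, which predicts that $B\setminus B^\sm$ has codimension at least two. We neither
assume nor prove that prediction.
\end{rmk}

\subsection{Main result}
Put $\Log_t=(-s^{-1}\log|z_i|)_i:(\C^*)^n\to\R^n$.

\begin{defn}\label{def:sf}
Let $U\subset B$ be open. A \emph{semi-flat chart} over $U$ is a family of holomorphic maps
$z_t$ to $(\C^*)^n$, defined on $X_t$ near any compact subset of $U$ for small $t$, such that:
\begin{enumerate}[(1)]
\item $\Log_tz_t$ converges locally uniformly to a homeomorphism $x$ from $U$ onto an open
set $V\subset\R^n$;
\item for convex open $V'\Subset V$ and small $t$, the map $z_t$ is a biholomorphism over
$\Log_t^{-1}(V')$;
\item on the cover given by $z=e^{-s(x+iy)}$, the metrics $g_t$ converge in $C^\infty_{loc}$ to
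\begin{equation}\label{eq:sf}
\tilde g=\textstyle\sum\varphi_{ab}(x)\,(dx_a\,dx_b+dy_a\,dy_b),\qquad \det D^2\varphi=\text{const}.
\end{equation}
\end{enumerate}
\end{defn}

The coordinates $x$ of two such charts differ locally by an element of
$GL_n(\Z)\ltimes\R^n$ (see the proof of Proposition \ref{prop:crit}). They define the integral
affine structure of the collapse. Let $X^\hyb=X^\an\sqcup\bigsqcup_tX_t$ be the hybrid space
over a small closed disc $\mathbb D$ \cite{BJ}. The precise form of Theorem \ref{thmA} is the following.

\begin{thm}\label{main}
There are a compact metric space $B$ and a continuous surjection $f:X^\an\to B$ with the
following properties.
\begin{enumerate}[(a)]
\item The distances $d_t$ and the function $d_B(f(\cdot),f(\cdot))$ together form a continuous
function on $X^\hyb\times_{\mathbb D}X^\hyb$. Thus $X_t\to B$, and points with hybrid limit
$\xi\in X^\an$ converge to $f(\xi)$.
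\item For $b\in B$ the following are equivalent:
\begin{enumerate}[(1)]
\item $b\in B^\sm$;
\item $b$ is $f$-smooth;
\item there is a semi-flat chart over a neighborhood of $b$.
\end{enumerate}
\item Near such a point, a single $n$-tuple of rational functions on $X$ is both an affinoid
torus chart for $f$ and a semi-flat chart.
\end{enumerate}
\end{thm}

The implication $(1)\Rightarrow(3)$ is a regularity theorem in differential geometry:
smoothness of the limit bounds the curvature of the collapsing metrics. Euclidean tangent
cones would not be enough, as the nodal fibers of a K3 surface show \cite{GW}.

\subsection{Relation to the literature}
Goto \cite{Go} proved the comparison of affine structures for abelian varieties and Kummer
surfaces. Goto and Odaka \cite{GO} proved the conjecture, in a hybrid form, for finite
quotients of abelian varieties. In these cases the limit metric is flat and explicit. We know
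of no other case in the literature. For K3 surfaces the collapse itself is described in
\cite{GW,OO}. Nicaise, Xu and Yu \cite{NXY} construct affinoid torus fibrations outside
codimension two, but these depend on a minimal model and do not involve the metric.

The closest general results are due to Y.~Li. He proved hybrid convergence of the potentials
\cite{Li25}. Using a theorem of Blum and Liu \cite{BL}, he also obtained semi-flat charts over an
open subset $R\subset\Sk(X)$ of full measure \cite{Li23,Li26}. We use these results and state
them in \S\ref{s:review}. They give the matching over $R$. Our task is to define $f$ on the
rest of $X^\an$ and to decide which points outside $R$ are smooth.

Our construction resembles that of Yuan \cite{Yu}, who matches the singular locus and affine
structure of a Lagrangian fibration with those of a non-archimedean fibration on its
\emph{mirror}. Developing \cite[\S8]{KS}, he embeds the base in a vector space by a map $j$,
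builds a map $F$ on the Berkovich space out of valuations and symplectic areas of discs, checks
that $F$ and $j$ have the same image, and sets $f=j^{-1}\circ F$. He then finds the smooth
points by exhibiting global functions that become torus coordinates. Analogous steps appear below for
the variety itself and its Ricci-flat metric. No formula for $F$ is available here, so areas of
holomorphic discs enter through inequalities.

Several techniques come from other sources. Distances are estimated through potentials in
\cite{Li21}. Ultrapowers of $\C$ are applied to degenerations in \cite{DHL,FG}. The iteration
in Corollary \ref{cor:vanish} is modeled on B\l ocki's uniqueness proof \cite{Bl}, and
Proposition \ref{prop:section} uses peak sections as in \cite{Ti}.

\subsection{Outline of the construction}
In \S\ref{s:f} we embed $B$ by distance functions. We show that each of them has a continuous
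limit on the Berkovich space over $\Bbbk$, by a length--area estimate and induction on
dimension. In \S\ref{s:control} we prove a vanishing principle for functions that obey the
length--area inequality on all curves. It is used to show that $f$ descends to $X^\an$ and
does not depend on choices.

Section \ref{s:smooth} treats a point $b\in B^\sm$. The Bochner formula shows that Hessians do
not concentrate near $b$, so the affine structure of $R$ extends across $b$. We then construct
sections of $L^k$ that look like monomials near $b$ on the skeleton. By the vanishing principle
they have no zeros over a neighborhood of $b$. In \S\ref{s:match} their ratios give the torus
chart, and the Cheng--Yau estimate gives the converse implication.

\section{Metric side: the collapse and its generic region}\label{s:review}

\subsection{Conventions}
We take $dd^c=\frac i\pi\partial\bar\partial$ and $g_t=2\pi\,\omega_t(\cdot,J\cdot)$, so that
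$\Delta=\tr_{\omega_t}dd^c$. Put $Hu=\nabla^2u+\nabla^2u(J\cdot,J\cdot)$. Then $u$ is
$\omega_t$-psh if and only if $g_t+Hu\ge0$. Let $\mu_t$ be the volume measure, normalized to
have mass one. Replacing $L$ by a power only rescales $g_t$, so we assume that $L$ is very ample
and sufficiently divisible.

A \emph{psh metric} on $L^\an$ means a uniform limit of Fubini--Study metrics
$\frac1k\max_i\log|\theta_i|$, written additively. We write
$dd^c\psi_1\wedge\dots\wedge dd^c\psi_n$ for the mixed Monge--Amp\`ere measure of psh metrics.

Fix a semistable snc model, with retraction $\ret$. An open $n$-dimensional face $\sigma$ of
$\Sk(X)$ corresponds to a point of the special fiber. Near this point choose rational coordinates
with $z_0\cdots z_n=t$ and a rational frame $\e$ of $L$. The \emph{model coordinates}
$z=(z_1,\dots,z_n)$ identify $\ret^{-1}(\sigma)$ with $\trop^{-1}(\sigma)$.

\subsection{Results on degenerations}
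\begin{enumerate}[label=(K\arabic*)]
\item\label{K1} The diameters of $(X_t,g_t)$ are bounded above and away from zero \cite{LT}. The
measures $\mu_t$ converge on $X^\hyb$ to the normalized integral Lebesgue measure $\mu_0$ of
$\Sk(X)$ \cite{BJ}.
\item\label{K2} For every probability measure $\lambda$ on $\Sk(X)$ there is a psh metric $\psi$
with $(dd^c\psi)^n=(L^n)\lambda$ \cite{BFJ,BGJKM}. Let $\phi$, or $\|\cdot\|$, be the solution for
$\mu_0$. Suitably normalized Hermitian metrics $|\cdot|$ on $L|_{X_t}$ with curvature $s\omega_t$
\emph{converge} to $\phi$ \cite[Theorem 1.2]{Li25}. This means that $|\theta|^{1/s}$ and
$\|\theta\|$ form a continuous function on the hybrid space for each local algebraic section $\theta$.
\item\label{K3} On any smooth polarized family, if continuous semipositive Hermitian metrics converge
to psh metrics, then their mixed Monge--Amp\`ere measures converge on the hybrid space
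(\cite{Fa}; see \cite[\S2.5]{Li25}).
\item\label{K4} If $(dd^c\psi)^n$ is absolutely continuous with respect to $\mu_0$, then
$\psi=\psi\circ\ret$ over an open subset of full measure in the open $n$-faces of $\Sk(X)$
\cite{Li26,BL}. Wherever a psh metric factors in this way, its Monge--Amp\`ere measure is $n!$
times the real Monge--Amp\`ere measure of its restriction to the face \cite{Vi}.
\item\label{K5} There is an open subset $R$ of full measure in these faces over which
$\phi=\phi\circ\ret$, and on which $\varphi=-\log\|\e\|$ is smooth with $\det D^2\varphi$ equal
to one positive constant. In model coordinates over $R$, the metrics $g_t$ converge to
\eqref{eq:sf} in $C^\infty_{loc}$ on the cover \cite{Li23}, \cite[\S2.7]{Li26}.
\end{enumerate}
Convergence \emph{over $R$} always refers to these covers.

\begin{lem}\label{lem:poly}
For a fixed projective embedding, $e^{-Cs}\omega_\FS\le\omega_t\le e^{Cs}\omega_\FS$.
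\end{lem}
\begin{proof}
Write $\omega=s\omega_t=\omega_\FS+dd^c\Phi$. By \ref{K2}, $\osc\Phi\le Cs$. The Chern--Lu
inequality for the map to projective space gives
$\Delta_\omega(\log\tr_\omega\omega_\FS-C\Phi)\ge\tr_\omega\omega_\FS-Cn$. Hence
$\tr_\omega\omega_\FS\le e^{Cs}$ by the maximum principle. Since the holomorphic volume form is
meromorphic in $t$, we also have $\omega^n\le e^{Cs}\omega_\FS^n$. This gives the other bound.
\end{proof}

\subsection{Ricci limits}\label{ss:ricci}
Take any sequence $t_\nu\to0$ and write $X_\nu,\omega_\nu,\mu_\nu$, and usually $s$ for $s_\nu$.
Pass to a subsequence with a measured Gromov--Hausdorff limit $(B,\mu)$, realized inside a compact
metric space $M$. Independence of the sequence is proved in \S\ref{ss:indep}. We use the following
standard consequences of $\mathrm{Ric}\ge0$ and the diameter bound \cite{CY,LY,CC,GMS}.
\begin{enumerate}[label=(R\arabic*)]
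\item\label{R1} Harmonic functions obey uniform mean value and gradient estimates on balls. On all
of $X_\nu$ we have $\|\nabla u\|_\infty\le C\|\Delta u\|_\infty$.
\item\label{R2} The measure $\mu$ has full support and satisfies a Poincar\'e inequality. The
midpoints between a point and a set $A$ have measure at least $2^{-2n}\mu(A)$. The heat kernel of
$B$ is continuous and determines $d_B$ by Varadhan's formula.
\item\label{R3} Sequences bounded in $H^1(X_\nu)$ subconverge in $L^2$ to elements of $H^1(B)$. Weak
Laplace equations and inequalities on open sets pass to such limits.
\end{enumerate}
Suppose $u\in H^1(B)$ and $\Delta u$ is Lipschitz. Approximate $\Delta u$ uniformly by smooth,
uniformly Lipschitz functions of mean zero on $X_\nu$, and solve the Poisson equation. By \ref{R1}
and \ref{R3} this gives \emph{Poisson approximations} $u_\nu\in C^\infty(X_\nu)$, with
\begin{equation}\label{eq:poisson}
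u_\nu\to u\ \text{ and }\ \Delta u_\nu\to\Delta u\ \text{ uniformly},\qquad
|\nabla u_\nu|+|\nabla\Delta u_\nu|\le C .
\end{equation}

\section{Non-archimedean side: the analytic fibration}\label{s:f}

Choose values of $\log t_\nu$, so that elements of $\Bbbk$ can be evaluated at $t_\nu$ for large
$\nu$. A projective variety $Z$ over $\Bbbk$ then has complex fibers $Z_\nu$, a Berkovich space
$Z^\an$ over the completion of $\Bbbk$, and a compact hybrid space
$Z^\hyb=Z^\an\sqcup\bigsqcup_\nu Z_\nu$. A net $P_\alpha\in Z_{\nu(\alpha)}$ with
$\nu(\alpha)\to\infty$ converges to $\xi$ if $|h(P_\alpha)|^{1/s}\to|h(\xi)|$ for all rational
functions $h$ regular at $\xi$. Put $\bar X=X_\Bbbk$.

\subsection{Asymptotic continuity}
Let $Z$ be smooth, connected and projective over $\Bbbk$.

\begin{defn}
Functions $u_\nu$ on $Z_\nu$ are \emph{asymptotically continuous} if for every $\epsilon>0$, each
$\xi\in Z^\an$ has a neighborhood $W\subset Z^\hyb$ with $\osc_{W\cap Z_\nu}u_\nu\le\epsilon$ for
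all $\nu$. Equivalently, $u(P_\alpha)-u(Q_\alpha)\to0$ for any nets
$P_\alpha,Q_\alpha\in Z_{\nu(\alpha)}$ with a common limit in $Z^\an$.

K\"ahler forms $\eta_\nu$ on $Z_\nu$ are \emph{tame} if $\eta_\nu\le e^{Cs}\omega_\FS$ and the forms
$s\eta_\nu$ are the curvatures of Hermitian metrics on an ample line bundle $A$ that converge to a
continuous metric on $A^\an$.
\end{defn}

The forms $\omega_\nu$ are tame by \ref{K2} and Lemma \ref{lem:poly}. If $\eta_\nu$ is tame and
$h:Z'\to Z$ is a morphism, then $h^*\eta_\nu+s^{-1}\omega_\FS$ is tame on $Z'$.

\begin{lem}\label{lem:conn}
Every neighborhood $W$ of $\xi\in Z^\an$ in $Z^\hyb$ contains a neighborhood $W'$ such that each
$W'\cap Z_\nu$ lies in one connected component of $W\cap Z_\nu$.
\end{lem}
\begin{proof}
The space $Z^\an$ is the inverse limit of the dual complexes of semistable snc models over the rings
$\C\{t^{1/m}\}$. Choose such a model, with retraction $\ret'$, and a small ball $O$ about $\ret'(\xi)$
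in barycentric coordinates, so that $\ret'^{-1}(\overline O)\subset W$. Let $Y$ be the connected closed
stratum whose open face contains $\ret'(\xi)$.

Cover $Y$ by finitely many polydiscs centered on $Y$ in which $t^{1/m}=z_0\cdots z_p$. In each of
them, take the points of $Z_\nu$ with $(\log|z_i|/\log|t_\nu^{1/m}|)_{i\le p}\in O$. This set is a
product of a convex set, a torus and a polydisc, so it is connected. If two polydiscs meet on $Y$,
they meet on its open stratum, and the two sets then intersect for large $\nu$. So the union of these
sets is connected. For large $\nu$ it lies in $W$, because it accumulates only in
$\ret'^{-1}(\overline O)$. It eventually contains any net converging to $\xi$.
\end{proof}

\begin{prop}\label{prop:ac}
Functions $u_\nu$ that are uniformly bounded, and uniformly Lipschitz for tame forms $\eta_\nu$, are
asymptotically continuous.
\end{prop}

\begin{proof}
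We use induction on $l=\dim Z$, the case $l=0$ being trivial. After rescaling $\eta_\nu$ we may take
$A$ very ample. Choose a finite map $q=[\theta_0:\dots:\theta_l]:Z\to\mathbb P^l$ given by sections of
$A$, and let $d$ be its degree. We work near a point of $Z^\an$ where $\theta_0\ne0$. On $\C^l$ consider
the sums over fibers, with multiplicity,
\[
S_\nu=q_*u_\nu,\qquad \Psi_\nu=q_*(-s^{-1}\log|\theta_0|).
\]
Both are continuous. The function $\Psi_\nu$ is psh, $dd^c\Psi_\nu=q_*\eta_\nu$, and $s\,dd^c\Psi_\nu$
has mass $d$ on each line. Steps 1--4 show that $S_\nu$ is asymptotically continuous.

\emph{Step 1: two estimates.} For $|p|,|p^*|\le e^{C_0s}$ we have
\begin{equation}\label{eq:holder}
|S_\nu(p)-S_\nu(p^*)|\le e^{Cs}|p-p^*|^{1/d}.
\end{equation}
By continuity we may assume that the segment $[p,p^*]$ avoids the branch locus. Each affine coordinate
of $Z$ is a root of a monic polynomial of degree $d$ over $\Bbbk[p_1,\dots,p_l]$. So it varies by at most
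$e^{Cs}|p-p^*|^{1/d}$ along each lift of the segment. The lifts are real algebraic arcs of bounded degree,
so their lengths obey a bound of the same form. Since $\eta_\nu\le e^{Cs}\omega_\FS$, this gives
\eqref{eq:holder}.

Next, let $D'\subset D$ be concentric closed discs in a line, with radii $\varrho'<\varrho$. Then
\begin{equation}\label{eq:la}
|\mathrm{mean}_DS_\nu-\mathrm{mean}_{D'}S_\nu|^2\le C\log(\varrho/\varrho')\int_Ddd^c\Psi_\nu .
\end{equation}
Indeed, $du_\nu\wedge d^cu_\nu\le C\eta_\nu$ gives $dS_\nu\wedge d^cS_\nu\le C\,dd^c\Psi_\nu$ on any line
not contained in the branch locus. Cauchy--Schwarz along rays proves the inequality for circle means, and
averaging proves it for discs. The remaining lines follow by continuity.

\emph{Step 2: a valued field.} Let $p_\alpha,p^*_\alpha$ be nets with the same limit in
$\mathbb A^{l,\an}$. Take limits along any ultrafilter refining the net. In the corresponding ultrapower
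of $\C$, the elements bounded by some $e^{Cs}$ form a valuation ring containing $\Bbbk$. Let $\KK$ be a
maximal subfield of this ring containing $\Bbbk$. By maximality, $\KK$ is algebraically closed and maps
isomorphically onto the residue field. It has the non-archimedean absolute value
$|a|=\lim|a_\alpha|^{1/s}$. A $\KK$-point of a variety over $\Bbbk$ is a net of complex points, which
converges to the associated Berkovich point.

Write $S(p)=\lim S_\nu(p_\alpha)$, and likewise $\Psi(p)$ and $u(P)$. Changing $p$ by a quantity smaller
than every $e^{-Cs}$ changes neither $S(p)$, by \eqref{eq:holder}, nor the hybrid limits of the points of
$q^{-1}(p)$. So we may assume $p,p^*\in\KK^l$. As they define the same seminorm, there is an isometric
$\Bbbk$-embedding $\iota$ of the algebraic closure of $\Bbbk(p)$ into $\KK$ with $\iota p=p^*$. It carries
$q^{-1}(p)$ to $q^{-1}(p^*)$, preserving multiplicities and images in $Z^\an$. By tameness,
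$\Psi(p)=\Psi(p^*)$. Thus $\Psi$ depends only on the hybrid limit of its argument.

\emph{Step 3: moving along a line.} Write $p=(p',a)$, and let $E\subset\KK$ be the algebraic closure of
$\Bbbk(p')$. We fix $p'$ and drop it from the notation. For $c\in\KK$ and $r>0$, let $S(c,r)$ and $m(c,r)$
be the limits of the mean of $S_\nu$ and of the mass of $s\,dd^c\Psi_\nu$ on the disc
$|z-c_\alpha|\le r^s$. By \eqref{eq:la},
\[
|S(c,r)-S(c,r')|^2\le C\log(r/r')\,m(c,r)\quad(r'<r),\qquad m(c,r)\le d.
\]
In particular $S(c,r)$ is continuous in $r$. We have $S(c,r)=S(c',r)$ if $|c-c'|<r$, since $S_\nu$ is
bounded, and then by continuity also if $|c-c'|=r$. By \eqref{eq:holder}, $S(c,r)=S(c)$ for $r\le r_0$,
where $r_0>0$ is uniform for bounded $c$.

Let $\rho=\mathrm{dist}(a,E)$. If $|z-a|<\rho$, then $z$ and $a$ define the same seminorm on $E[T]$, so
$\Psi(z)=\Psi(a)$. Hence for $r''<\rho$ the oscillation of $\Psi_\nu$ on the disc of radius $r''^s$ about
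$a_\alpha$ tends to zero. Jensen's formula gives $m(a,r)=0$ for $r<\rho$. Therefore
\begin{equation}\label{eq:down}
S(a)=\lim_{r\downarrow\rho}S(a,r),
\end{equation}
and this also holds when $\rho=0$.

Let $r>\rho$ belong to the dense group $|E^\times|$. Choose $a_0,c\in E$ with $|a-a_0|\le r=|c|$, and put
$a_i=a_0+ic$ for integers $i\ge0$. For $r'<r$ the discs of radius $r'$ about the $a_i$ are disjoint, so
$\sum_im(a_i,r')\le d$. Thus $S(a_i)-S(a_i,r')\to0$ as $i\to\infty$. Also
$|S(a_i,r')-S(a,r)|^2\le Cd\log(r/r')$. Letting $r'\uparrow r$ gives
\begin{equation}\label{eq:gen}
S(a,r)=\lim_{i\to\infty}S(a_i).
\end{equation}

\emph{Step 4: the induction.} A point $P$ of the fiber over $(p',a_i)$ is defined over $E$. So it is a
generic point of a subvariety over $\Bbbk$ of dimension less than $l$. The points $P$ and $\iota P$ lift to
a resolution of this subvariety, and the lifts have the same hybrid limit. By induction,
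$u(P)=u(\iota P)$. Summing over the fiber gives $S(p',a_i)=S(\iota p',\iota a_i)$. Formulas \eqref{eq:down}
and \eqref{eq:gen} also hold for $p^*$, with the same $\rho$ and the points $\iota a_i$. Hence $S(p)=S(p^*)$.

\emph{Step 5: separating the sheets.} Apply the above to $u_\nu,u_\nu^2,\dots,u_\nu^d$. These power sums
determine continuously the unordered values of $u_\nu$ on a fiber of $q$. So, given $\epsilon$, our point
has a neighborhood $W$ such that each $u_\nu(W\cap Z_\nu)$ is covered by $d$ intervals of length $\epsilon$.
On the neighborhood $W'$ of Lemma \ref{lem:conn}, the oscillation of $u_\nu$ is at most $d\epsilon$.
\end{proof}

\subsection{The embedding $j$ and the definition of $f$}\label{ss:def}
Let $(b_i)$ be a dense sequence in $B$, and put $u^i=d_M(\cdot,b_i)$. The map
\[
j=(u^i)_i:B\to\R^{\mathbb N}
\]
is a topological embedding. By Proposition \ref{prop:ac}, the restrictions of $u^i$ to the $X_\nu$ are
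asymptotically continuous. Since $\Bbbk$-points are dense, every hybrid neighborhood of a point of
$\bar X^\an$ meets $X_\nu$ for all large $\nu$. So the limit of $u^i$ along a nonprincipal ultrafilter on
$\mathbb N$ is a continuous function $F_i$ on $\bar X^\an$.

Extend $F_i$ continuously to $\bar X^\hyb$. By compactness, $\sup_{X_\nu}|u^i-F_i|$ tends to zero along the
ultrafilter. Pass to a subsequence along which it tends to zero for every $i$. If a net converges to $\xi$ in
$\bar X^\hyb$ and to $b$ in $M$, then $F=(F_i)_i$ satisfies $F(\xi)=j(b)$. Every $\xi\in\bar X^\an$ and every
$b\in B$ occurs in such a pair. Hence $F(\bar X^\an)=j(B)$, and we define
\[
\bar f=j^{-1}\circ F:\bar X^\an\to B .
\]
Together with the inclusions of the $X_\nu$, it forms a continuous map $\bar X^\hyb\to M$.

We regard $R$ as a subset of $\bar X^\an$ by means of the monomial points, which are Galois invariant. By
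\ref{K5}, the tori over $R$ have diameter $O(1/s)$, and a path that leaves a model chart from a compact part
of it has length bounded below. So $\bar f$ embeds $R$ as an open subset of $B^\sm$ with metric
$g=D^2\varphi$. We have $\bar f^{-1}(R)=\ret^{-1}(R)$, and $\bar f=\ret$ there. By \ref{K1},
$\mu=\bar f_*\mu_0$. Thus $R$ has full $\mu$-measure and is dense in $B$.

\section{Area control: descent and independence of choices}\label{s:control}

\subsection{A vanishing principle}
For a smooth connected projective curve $Y\subset\bar X$, put $m_Y=dd^c\phi|_Y$.

\begin{defn}
A continuous function $w$ on $\bar X^\an$ is \emph{controlled} if there is a constant $c$ with the following
property. For every $Y$, every semistable model of $Y$ with retraction $\ret_Y$, and every segment $I=[a,b]$ in
an open edge of its skeleton,
\[
|w(a)-w(b)|^2\le c\,|I|\;m_Y(\ret_Y^{-1}I).
\]
\end{defn}

Controlled functions form a vector space. It does not depend on the sequence $t_\nu$, and it is Galois
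invariant because $\phi$ is defined over $K$.

\begin{lem}\label{lem:control}
If $u$ is Lipschitz on $B$, then $u\circ\bar f$ is controlled.
\end{lem}
\begin{proof}
Extend $u$ to a Lipschitz function on $M$. The segment corresponds to an annulus
$\{e^{-sb}\le|z|\le e^{-sa}\}$ in $Y_\nu$. By Cauchy--Schwarz, the mean square length of its radial paths is at
most $|I|$ times its $s\omega_\nu$-area. The uniform measures on the boundary circles converge to $\delta_a$ and
$\delta_b$. By \ref{K3}, the upper limit of the area is at most $m_Y(\ret_Y^{-1}I)$.
\end{proof}

\begin{prop}\label{prop:prop}
Let $w$ be controlled, let $\psi,\psi_2,\dots,\psi_n$ be psh metrics, and put
$T=dd^c\psi_2\wedge\dots\wedge dd^c\psi_n$. If $\int w^2\,dd^c\phi\wedge T=0$, then
$\int w^2\,dd^c\psi\wedge T=0$.
\end{prop}
\begin{proof}
First consider a curve $Y$ with a skeleton $\Gamma$. The control implies that $w|_\Gamma$ lies in $H^1$ and that
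$(w')^2d\ell\le c\,(\ret_Y)_*m_Y$. Let $h$ be a difference of two Fubini--Study metrics on $L$, both determined on
the model. Then $\int_\Gamma(h')^2=-\int_Y h\,dd^ch\le2\|h\|_\infty\deg Y$, and so
\[
\Big|\int_Yw^2\,dd^ch\Big|=2\Big|\int_\Gamma ww'h'\Big|
\le2\Big(c\int_Y(w\circ\ret_Y)^2dm_Y\Big)^{1/2}\big(2\|h\|_\infty\deg Y\big)^{1/2}.
\]
Refine the model, so that $w\circ\ret_Y\to w$ uniformly, and then let $h\to\psi-\phi$. We obtain
\begin{equation}\label{eq:cs}
\int w^2\,dd^c\psi\wedge T\le\mathcal I+C\sqrt{\mathcal I},\qquad
\mathcal I=\int w^2\,dd^c\phi\wedge T,
\end{equation}
for $T=(L^n)[Y]/\deg Y$, with $C$ independent of $Y$.

Now suppose that $\psi_2,\dots,\psi_n$ are Fubini--Study metrics, each defined by sections that span a very ample
system in $|kL|$. From each set of sections take a general $\C$-linear combination, and let $Y$ be the smooth curve
they cut out. At any prescribed finite set of points, a general combination has norm equal to the maximum of the
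norms of the sections. By the Poincar\'e--Lelong formula and integration by parts,
\[
\int h\,dd^c\psi'\wedge T=k^{1-n}\int_Yh\,dd^c\psi'
\]
for any finitely many model functions $h$ and Fubini--Study metrics $\psi'$ given in advance. Approximate first $w^2$,
and then $\phi$ and $\psi$. By the Chern--Levine--Nirenberg inequality the errors are uniform in $Y$. This proves
\eqref{eq:cs} for such $T$, and uniform approximation of the $\psi_i$ proves it in general.
\end{proof}

\begin{cor}\label{cor:vanish}
A controlled function that vanishes on $R$ is zero. The map $\bar f$ descends to a continuous surjection
$f:X^\an\to B$.
\end{cor}
\begin{proof}
If $w|_R=0$, then $\int w^2(dd^c\phi)^n=0$. Applying Proposition \ref{prop:prop} $n$ times gives
$\int w^2(dd^c\psi)^n=0$ for all psh $\psi$. Every divisorial point is charged by the metric of some ample model, and
divisorial points are dense. So $w=0$.

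Apply this to $w=u^i\circ\bar f-u^i\circ\bar f\circ\gamma$, for $\gamma$ in the Galois group. It follows that $\bar f$
is invariant, and $X^\an$ is the quotient of $\bar X^\an$ by this group.
\end{proof}

\subsection{Independence of the sequence}\label{ss:indep}

\begin{lem}\label{lem:green}
If $u\in H^1(B)$ has Lipschitz Laplacian and $\psi$ is a psh metric, then
\[
\int_R(\psi-\phi)\,\Delta u\,d\mu_0
=\frac n{(L^n)}\int(u\circ f)\,(dd^c\psi-dd^c\phi)\wedge(dd^c\phi)^{n-1}.
\]
\end{lem}
\begin{proof}
We may assume that $\psi$ is a Fubini--Study metric. Then $\psi-\phi$ is the hybrid limit of $\omega_\nu$-psh functions
$v_\nu$. For the Poisson approximations $u_\nu$,
\[
\int v_\nu\,\Delta u_\nu\,d\mu_\nu=\frac n{(L^n)}\int u_\nu\;s\,dd^cv_\nu\wedge(s\omega_\nu)^{n-1}.
\]
Since $u_\nu$ has hybrid limit $u\circ f$, we conclude by \ref{K1} and \ref{K3}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(a)]
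Let $(B,f)$ and $(B',f')$ come from two sequences. Then $L^2(B)=L^2(R)=L^2(B')$. Given $h\in C_c^\infty(R)$ of mean zero,
solve $\Delta u=h$ on $B$ and $\Delta u'=h$ on $B'$, with $u$ and $u'$ of mean zero. Put $w=u\circ f-u'\circ f'$. By Lemma
\ref{lem:green},
\begin{equation}\label{eq:orth}
\int w\,dd^c\psi\wedge(dd^c\phi)^{n-1}=0\qquad\text{for all psh }\psi .
\end{equation}
For small $\epsilon$, use \ref{K2} to solve $(dd^c\psi)^n=(L^n)(1+\epsilon w)\mu_0$. Apply \ref{K4} and Minkowski's
determinant inequality to $(1-\tau)\phi+\tau\psi$, and differentiate at $\tau=0$. This gives
\[
dd^c\psi\wedge(dd^c\phi)^{n-1}\ge(L^n)(1+\epsilon w)^{1/n}\mu_0 .
\]
The two sides have total masses that differ by $O(\epsilon^2)$. So \eqref{eq:orth} reads
$\frac\epsilon n\int w^2d\mu_0=O(\epsilon^2)$, and $w=0$ on $R$.

Hence $B$ and $B'$ have the same Laplacian on $L^2(R)$, and the same heat kernel on $R\times R$. By \ref{R2}, the identity
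of $R$ extends to an isometry $B\cong B'$. By Lemma \ref{lem:control} and Corollary \ref{cor:vanish}, it carries $f$ to
$f'$ on all of $X^\an$.

Extend $d_B(f(\cdot),f(\cdot))$ to a continuous function $\delta$ on $X^\hyb\times_{\mathbb D}X^\hyb$. We have shown that
every sequence $t\to0$ has a subsequence along which $\sup_{X_t\times X_t}|d_t-\delta|\to0$. This proves (a).
\end{proof}

We continue to work along a sequence as in \S\ref{ss:def}, and pass to subsequences freely.

\section{Smooth points of the limit metric}\label{s:smooth}

\subsection{Hessians do not concentrate}
Let $g$ be the metric of $B^\sm$. This manifold has dimension $n$, since $R$ is dense. On it,
$\mu=c\,\mathbf 1_R\,\mathrm{vol}_g$ for a constant $c$. We claim that
\[
\mathrm{vol}_g(B^\sm\setminus R)=0 .
\]
Indeed, any $b\in B^\sm$ is the midpoint of nearby points $o$ and $a$ with $a\in R$. Applying \ref{R2} to small balls about
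$a$ gives $\mu(B(b,r))\ge c'r^n$. So $B^\sm\setminus R$ has no point of density. Consequently the Laplacian of $B$ acts on
$C_c^\infty(B^\sm)$ as the Riemannian one.

\begin{lem}\label{lem:tight}
Let $u\in C_c^\infty(B^\sm)$, with Poisson approximations $u_\nu$. Then $u_\nu\to u$ in $C^2_{loc}$ over $R$, and the Hessian
$\tilde\nabla^2u$ for the metric $\tilde g$ is bounded on $R$. For each $\epsilon>0$ there is a compact set $Q\subset R$ with
\[
\limsup_\nu\int_{X_\nu\setminus Q_\nu}(1+|\nabla^2u_\nu|^2)\,d\mu_\nu\le\epsilon ,
\]
where $Q_\nu$ is the part of the model charts lying over $Q$.
\end{lem}
\begin{proof}
The convergence follows from \eqref{eq:poisson} and Schauder estimates. Since $\tilde g$ is Ricci-flat, the Bochner formula
gives, on $R$,
\[
|\tilde\nabla^2u|^2=\tfrac12\Delta|\nabla u|^2-\langle\nabla u,\nabla\Delta u\rangle .
\]
The right side involves only $g$. It is a smooth function with compact support in $B^\sm$, and its integral is
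$\int(\Delta u)^2d\mu$. On the other hand,
\[
\int|\nabla^2u_\nu|^2d\mu_\nu=\int(\Delta u_\nu)^2d\mu_\nu\longrightarrow\int(\Delta u)^2d\mu
=\int_R|\tilde\nabla^2u|^2d\mu .
\]
So compact subsets of $R$ account for all the mass in the limit.
\end{proof}

\subsection{Extension of the affine structure}

\begin{prop}\label{prop:affine}
Each point of $B^\sm$ has smooth coordinates $x$, locally affine on $R$, in which $g=D^2\varphi$ for a smooth function
$\varphi$ with $\det D^2\varphi$ constant.
\end{prop}
\begin{proof}
Let $D$ be the flat connection of $R$. Choose $y^1,\dots,y^n\in C_c^\infty(B^\sm)$ that are coordinates on a neighborhood $U$
of the point. On $R\cap U$ put
\[
\Gamma^a=Ddy^a,\qquad\beta^{ab}=\Gamma^a(\cdot,\nabla y^b).
\]
Up to sign, the components of the $\Gamma^a$ are the Christoffel symbols of $D$. For the metric $\tilde g$ and horizontal
vectors $\xi,\xi'$, we have $Hy^a(\xi,\xi')=\Gamma^a(\xi,\xi')$ and $Hy^a(\xi,J\xi')=0$. So $\Gamma$ is bounded by Lemma
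\ref{lem:tight}.

On $R$, both $d\beta^{ab}$ and $\dv\beta^{ab}$ are polynomials in $\Gamma$ with coefficients smooth on $U$. For $d\beta^{ab}$
this holds because $D\Gamma^a$ is totally symmetric. For $\dv\beta^{ab}$, use the identity
$\varphi^{ij}y_{ijk}=\partial_k\Delta y-(\partial_k\varphi^{ij})y_{ij}$ in affine coordinates. We claim that these formulas
hold on all of $U$ in the sense of distributions.

Let $\chi\in C_c^\infty(U)$. Form the following vector fields on $X_\nu$ from the Poisson approximations of $\chi$ and the $y$'s:
\[
\chi\,Hy^a(\nabla y^b,\cdot)^\sharp,\qquad\chi\sum_{\text{cyclic}}\alpha(\xi_2,\xi_3)\,\xi_1,
\]
where $\alpha=2\pi\,dd^cy^a$ and $(\xi_1,\xi_2,\xi_3)=(\nabla y^c,\nabla y^e,J\nabla y^b)$. We have $\dv Hy=d\Delta y$ and
$d\alpha=0$. So the divergences of both fields are bounded by $C(1+\sum_a|\nabla^2y^a_\nu|^2)$. Over $R$ the fields converge
locally uniformly to
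\[
\chi\,(\beta^{ab})^\sharp,\qquad\chi\,\big(\beta^{ab}(\xi_2)\xi_1-\beta^{ab}(\xi_1)\xi_2\big).
\]
Write $W_\nu\to W$ for either field. For $\eta\in C_c^\infty(R)$ with $0\le\eta\le1$,
\[
\int\eta\dv W\,d\mu=\lim\int\eta\dv W_\nu\,d\mu_\nu=-\lim\int(1-\eta)\dv W_\nu\,d\mu_\nu .
\]
Let $\eta$ equal $1$ on larger and larger compact sets. Lemma \ref{lem:tight} gives $\int_R\dv W\,d\mu=0$. For the first field
this is the claim about $\dv\beta^{ab}$. For the second it is the claim about $d\beta^{ab}$, since
$\dv(\beta(\xi_2)\xi_1-\beta(\xi_1)\xi_2)-d\beta(\xi_1,\xi_2)$ contains no derivative of $\beta$.

The system $(d,\dv)$ is elliptic, and the $\beta^{ab}$ determine $\Gamma$ linearly. So $\Gamma\in W^{1,p}_{loc}$ for all
$p<\infty$, and $\Gamma$ is smooth by iteration. Thus $D$ extends smoothly to $U$. By density of $R$, it remains flat and
torsion free, $Dg$ remains symmetric, and the volume form remains parallel.
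\end{proof}

In such coordinates $\mu$ is a constant multiple of $dx$, and $\Delta=\varphi^{ab}\partial_a\partial_b$. For the rest of the
section, $U$ is a coordinate ball whose closure lies in such a chart.

\subsection{Plurisubharmonic weights}

\begin{lem}\label{lem:convex}
Uniformly bounded smooth $\omega_\nu$-psh functions $v_\nu$ subconverge in $L^2$ to some $v\in H^1(B)$. On $U$, the function
$\varphi+v$ agrees almost everywhere with a convex function.
\end{lem}
\begin{proof}
Since $\Delta v_\nu\ge-n$, we have $\int|\nabla v_\nu|^2d\mu_\nu\le n\osc v_\nu$, so \ref{R3} applies. Let $\xi$ be a constant
vector field on $U$ and let $\chi\in C_c^\infty(U)$. Choose $y\in C_c^\infty(B^\sm)$ equal to $\xi\varphi$ on $U$, so that
$\nabla y=\xi$ there. Put $\xi_\nu=\nabla y_\nu$ and
\[
W_\nu=\dv\big(\chi_\nu^2(\xi_\nu\otimes\xi_\nu+J\xi_\nu\otimes J\xi_\nu)\big).
\]
Integration by parts gives
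\[
0\le\int\chi_\nu^2\,(g_\nu+Hv_\nu)(\xi_\nu,\xi_\nu)\,d\mu_\nu
=\int\big(\chi_\nu^2|\xi_\nu|^2-dv_\nu(W_\nu)\big)\,d\mu_\nu .
\]
We have $|W_\nu|\le C(1+|\nabla^2y_\nu|)$. By Lemma \ref{lem:tight} and Cauchy--Schwarz, the limit can be computed over $R$. There
$dv_\nu\to dv$ weakly, and $W_\nu$ converges locally uniformly to a field with horizontal part $\xi(\chi^2)\,\xi$. Hence
\[
\int_U\big(\chi^2\,\xi\xi\varphi-\xi(\chi^2)\,\xi v\big)\,dx\ge0 .
\]
This says that $\xi\xi(\varphi+v)\ge0$ as a distribution on $U$.
\end{proof}

\begin{lem}\label{lem:weight}
Let $w\in C_c^\infty(U)$ with $D^2(\varphi+w)>0$. There are $c_1>0$ and smooth functions $v_\nu$ on $X_\nu$ with
$\omega_\nu+dd^cv_\nu\ge c_1\omega_\nu$ such that, for each compact $Q\subset R$ and each $k>0$,
\[
\sup_{Q_\nu}(v_\nu-w)\le o(1),\qquad\int_{Q_\nu}e^{-2ks(v_\nu-w)}d\mu_\nu\le e^{o(s)} .
\]
\end{lem}
\begin{proof}
It suffices to treat $c_1=0$: apply that case to $w/(1-c_1)$ for small $c_1>0$, and multiply by $1-c_1$.

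Put $\rho=\det D^2(\varphi+w)/\det D^2\varphi$, extended by $1$ outside $U$. Then $\int\rho\,d\mu=1$. Choose smooth $G_\nu$
converging uniformly to $\log\rho-w$. By the Aubin--Yau theorem we can solve
\[
(\omega_\nu+dd^cv_\nu)^n=e^{v_\nu+G_\nu}\omega_\nu^n .
\]
The maximum principle bounds $v_\nu$ uniformly. Let $v$ be a limit as in Lemma \ref{lem:convex}. Comparing total masses gives
$\int e^{v-w}\rho\,d\mu=1$.

We show that $v=w$. Let $\mathcal A=\rho\,(D^2(\varphi+w))^{-1}$ on $U$, extended by $g^{-1}$ outside $U$. On $U$ it is a constant
multiple of a cofactor matrix, so it is divergence free. The inequality of arithmetic and geometric means, passed to the limit
over $R\cap U$, gives
\[
\mathcal A^{ab}\partial_a\partial_b(\varphi+v)\ge n\rho\,e^{(v-w)/n}.
\]
The left side is a nonnegative measure on $U$ by Lemma \ref{lem:convex}, and $U\setminus R$ is null. So the inequality holds on
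$U$, and $\dv(\mathcal A\,d(v-w))\ge\rho(v-w)$ there. The same inequality of means gives $\Delta v_\nu\ge v_\nu+G_\nu$, so
$\Delta v\ge v$ away from the support of $w$. Hence $\dv(\mathcal A\,d(v-w))\ge\rho(v-w)$ weakly on $B$. Testing with $(v-w)_+$
gives $v\le w$, and the mass identity forces $v=w$.

Now work in a model chart over $R$. The psh functions $p_\nu=v_\nu-s^{-1}\log|\e|$ converge in $L^1_{loc}$ to the smooth function
$p=w-\log\|\e\|$ of $x$. Hartogs' lemma gives the first estimate. Let $M_\nu(x)$ be the maximum of $p_\nu$ on the torus over $x$.
It is convex, and it converges locally uniformly to $p$. As $p$ is $C^1$, the subgradients of $M_\nu$ converge locally uniformly
to $\nabla p$.

Fix $x_0\in Q$ and a point of the torus over $x_0$ where the maximum is attained. On the cover, take the ball of radius $\Lambda/s$
about this point, where $\Lambda$ is a large dimensional constant. The psh function
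\[
2ks\big(p_\nu-M_\nu(x_0)-\nabla p(x_0)\cdot(x-x_0)\big)
\]
vanishes at the center and is less than $1$ on the ball, for $\nu$ large independently of $x_0$. By \cite[Theorem 4.4.5]{Ho}, the
exponential of its negative has bounded mean on the ball of half the radius. That ball covers all tori with $|x-x_0|\le1/s$.
Summing over $O(s^n)$ points $x_0$ gives the second estimate.
\end{proof}

\subsection{Sections without zeros}

\begin{lem}\label{lem:nozero}
Let $0\ne\theta\in H^0(X,L^k)$ and let $U'\subset U$ be open. Suppose that $\log\|\theta\|$, regarded as a function on $R$,
satisfies $\Delta\log\|\theta\|=-nk$ as a distribution on $U'$. Then $\theta$ has no zero in $f^{-1}(U')$.
\end{lem}
\begin{proof}
Put $\psi_N=\phi+\frac1k\max\{\log\|\theta\|,-N\}$. This is a psh metric, and for large $N$ the truncation is inactive on $\Sk(X)$.
Let $\chi\in C_c^\infty(U')$ and $w=\chi\circ f$. Lemma \ref{lem:green} with $u=\chi^2$ gives
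\[
\int w^2\,dd^c\psi_N\wedge(dd^c\phi)^{n-1}=0 .
\]
The function $w$ is controlled. Applying Proposition \ref{prop:prop} $n-1$ times, we may replace $\phi$ here by the metric $\psi$ of
any ample model. As $N\to\infty$, the measures $k\,dd^c\psi_N\wedge(dd^c\psi)^{n-1}$ converge to the measure $(dd^c\psi)^{n-1}$ of the
divisor of $\theta$, by Poincar\'e--Lelong. As $\psi$ varies, the supports of the latter measures are dense in the analytification of
the divisor. So $w$ vanishes on the divisor, for every $\chi$.
\end{proof}

Let $b$ be the center of $U$. Since $\varphi$ is strictly convex, there is a smaller ball $U'$ about $b$ for which the set
\[
\mathcal L=\{\ell\text{ affine}:\ \ell>\varphi\text{ on }\overline{U'},\ \ \ell<\varphi\text{ on }\partial U\}
\]
is nonempty. This set is open. Fix $a\in R\cap U'$, lying in the face $\sigma_0$. Change $x$ by an affine map and $\varphi$ by an
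affine function so that, near $a$, we have $x=\trop z$ and $\varphi=-\log\|\e\|$.

\begin{prop}\label{prop:section}
Let $m\in\Z^n$ and $k\ge1$, and suppose that $\ell=c_0-m\cdot x/k$ belongs to $\mathcal L$ for some $c_0$. Put
$\Phi=-m\cdot x-k\varphi$. There is $\theta\in H^0(X,L^k)$ such that:
\begin{enumerate}[(1)]
\item $\log\|\theta\|=\Phi$ on $R\cap U'$;
\item $\theta$ has no zero in $f^{-1}(U')$;
\item $\theta=z^m\e^k(1+h)$ with $|h|<1$ over a neighborhood of $a$.
\end{enumerate}
\end{prop}
\begin{proof}
\emph{Step 1: Laurent coefficients.} Let $\mathcal H=H^0(X,L^k)$. On each face $\sigma$, expand
$\theta=\sum_{m'}\lambda_{\sigma,m'}(\theta)\,z^{m'}\e^k$. Each $\lambda_{\sigma,m'}$ is a linear form $\mathcal H\to K_0$. It
specializes at $t_\nu$ to the corresponding Laurent coefficient on $H^0(X_\nu,L^k)$. For $y\in\sigma$,
\begin{equation}\label{eq:gauss}
\|\theta\|(y)=\max_{m'}|\lambda_{\sigma,m'}(\theta)|\,\|z^{m'}\e^k\|(y).
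\end{equation}
Let $\mathcal M\subset\mathcal H^*$ be the $\C\{t\}$-module generated by all $c\,\lambda_{\sigma,m'}$ with $c\in K_0$ and
\begin{equation}\label{eq:strict}
|c|\,e^{\Phi(y)}<\|z^{m'}\e^k\|(y)\quad\text{for some }y\in\sigma\cap R\cap U'.
\end{equation}
By \eqref{eq:gauss} this module is bounded, so finitely many of these elements generate it. We claim that
$\lambda_0:=\lambda_{\sigma_0,m}$ does not lie in $\mathcal M$.

\emph{Step 2: peak sections.} Put $\Phi_\epsilon=\Phi+k\epsilon|x-a|^2$. Choose $\epsilon>0$ so small that \eqref{eq:strict} still
holds for the finitely many generators with $\Phi_\epsilon$ in place of $\Phi$. Let $\varphi+w$ be a regularized maximum of $\varphi$
and $\ell+\epsilon|x-a|^2$. For small $\epsilon$ and a fine regularization, we have $w\in C_c^\infty(U)$, $D^2(\varphi+w)>0$, and
$k(w-c_0)=\Phi_\epsilon$ on $U'$. Take $v_\nu$ from Lemma \ref{lem:weight}.

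Let $\chi(x)$ be a cutoff with small support in the model chart, equal to $1$ near $a$. The form $\bar\partial\chi\cdot z^m\e^k$ is
supported away from $a$, where $\log\|z^m\e^k\|=\Phi<\Phi_\epsilon$. By Lemma \ref{lem:weight}, its squared $L^2$ norm for the weight
$e^{-2ks(v_\nu-c_0)}$ is at most $e^{-2\kappa s}$, for some $\kappa>0$. The weighted metric on $L^k$ has curvature at least
$ksc_1\omega_\nu$, and $X_\nu$ is Ricci-flat. H\"ormander's estimate and the bound $v_\nu\le w+o(1)$ give $\tau_\nu$ with
\[
\bar\partial\tau_\nu=\bar\partial\chi\cdot z^m\e^k,\qquad
\int_{Q_\nu}|\tau_\nu|^2e^{-2s\Phi_\epsilon}d\mu_\nu\le e^{-\kappa s}
\]
for each compact $Q\subset R\cap U'$ and large $\nu$. The section $\theta_\nu=\chi z^m\e^k-\tau_\nu$ is holomorphic, and
$\int_{Q_\nu}|\theta_\nu|^2e^{-2s\Phi_\epsilon}d\mu_\nu\le e^{o(s)}$.

Apply Parseval's identity over small neighborhoods of $a$ and of $y\in\sigma\cap R\cap U'$. We get $\lambda_0(\theta_\nu)\to1$ and
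\[
\limsup_\nu|\lambda_{\sigma,m'}(\theta_\nu)|^{1/s}\;\|z^{m'}\e^k\|(y)\le e^{\Phi_\epsilon(y)} .
\]
By the choice of $\epsilon$, it follows that $\lambda(\theta_\nu)\to0$ for every $\lambda\in\mathcal M$. This proves the claim.

\emph{Step 3: an algebraic section.} Complete a basis of the free module $\mathcal M$ to a basis of $\mathcal H^*$. Since
$\lambda_0\notin\mathcal M$, a multiple $\theta$ of one of the dual basis vectors satisfies $\lambda_0(\theta)=1$ and
$|\lambda(\theta)|<1$ for all $\lambda\in\mathcal M$.

Then $\|\theta\|\le e^\Phi$ on $R\cap U'$. Otherwise, by \eqref{eq:gauss}, some $c=1/\lambda_{\sigma,m'}(\theta)$ would satisfy
\eqref{eq:strict}, and $c\,\lambda_{\sigma,m'}\in\mathcal M$ would take the value $1$ on $\theta$. Near $a$ the monomial $z^m\e^k$
attains the bound. The other monomials have different slopes, so they are strictly smaller there. This proves (3).

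Apply Lemma \ref{lem:convex} to $\frac1{2ks}\log(|\theta|^2+e^{-2Ns})$, with $N$ large. It shows that $\log\|\theta\|+k\varphi$ extends
from $R\cap U'$ to a convex function on $U'$. This function is at most $-m\cdot x$, with equality at the interior point $a$. So equality
holds on $U'$, which is (1). Since $\Delta\Phi=-nk$, Lemma \ref{lem:nozero} gives (2).
\end{proof}

\section{Matching of singular loci and affine structures}\label{s:match}

\subsection{Invertible functions give semi-flat charts}

\begin{prop}\label{prop:crit}
Let $U\subset B$ be open, and let holomorphic maps $Z_\nu$ to $(\C^*)^n$ satisfy condition (1) of Definition \ref{def:sf}, with $V$
convex. Then $U\subset B^\sm$, and the norm of $s^{-n}\bigwedge_id\log Z_{i,\nu}$ converges locally uniformly to a positive constant.
If $x$ agrees with the tropicalization of the model coordinates near one point of $R\cap U$, then $Z_\nu$ is a semi-flat chart.
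\end{prop}
\begin{proof}
Put $\zeta_i=-s^{-1}\log Z_{i,\nu}$. The functions $\mathrm{Re}\,\zeta_i$ are harmonic and locally bounded. By \ref{R1}, $|d\zeta_i|$ is
locally bounded. Over $R\cap U$ these pluriharmonic functions converge smoothly to $x$. So $x$ is locally affine there. Its linear part
$A$ is, for large $\nu$, the integer matrix of winding numbers of $Z_\nu$ on the model tori. It is invertible over $\R$ because $x$ is
injective.

Let $\mathcal J_\nu$ be the quotient of $d\zeta_1\wedge\dots\wedge d\zeta_n$ by a holomorphic volume form of unit norm. It is holomorphic and
locally bounded, so it is locally uniformly Lipschitz by \ref{R1}. Over $R\cap U$, its modulus converges to a fixed positive multiple of
$|\det A|$. Hence $|\mathcal J_\nu|$ converges on $U$ to a locally Lipschitz function whose gradient vanishes almost everywhere. By the
Poincar\'e inequality, this function is a positive constant.

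Let $V'\Subset V$ be convex and open. Over $V'$, the upper bound on $|d\zeta_i|$ and the lower bound on $|\mathcal J_\nu|$ give
\[
C^{-1}\textstyle\sum|d\zeta_i|^2\le g_\nu\le C\sum|d\zeta_i|^2 .
\]
So $Z_\nu$ is a proper local biholomorphism over $\Log_\nu^{-1}(V')$, that is, a finite covering. Over a point of $R$, the fiber of
$\mathrm{Re}\,\zeta$ is a graph over a model torus. Hence the covering is connected and has degree $|\det A|$.

On the universal cover $V'\times\R^n$ we now have Ricci-flat K\"ahler metrics that are uniformly equivalent to the Euclidean one. The local
Calabi estimates \cite{SW} bound all their derivatives. Over the dense set $x(R\cap U)$ they converge to a metric of the form \eqref{eq:sf}.
So they converge smoothly everywhere to a metric of that form. The torus fibers have diameter $O(1/s)$, so $d_B$ is locally the distance of
$D^2\varphi$, and $U\subset B^\sm$. If $A$ is the identity at one point, the covering has degree one.
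\end{proof}

\subsection{From smooth metrics to affinoid tori}

\begin{proof}[Proof of $(1)\Rightarrow(2),(3)$ and of (c) in Theorem \ref{main}]
Let $b\in B^\sm$, and take $U'$, $a$ and $\mathcal L$ as before Proposition \ref{prop:section}. Since $\mathcal L$ is open, for large $k$ it
contains functions with slopes $-m_0/k,\dots,-m_n/k$, where $m_0\in\Z^n$ and $m_i-m_0$ is the $i$-th standard basis vector. Let
$\theta_0,\dots,\theta_n$ be the corresponding sections, and put $Z_i=\theta_i/\theta_0$.

These rational functions are invertible on $f^{-1}(U')$. So on $X_\nu$ the components of $\Log_\nu Z$ are harmonic and bounded near each compact
subset of $U'$. By \ref{R1} they subconverge locally uniformly to a continuous map $x'$ on $U'$, and $\trop Z=x'\circ f$. Proposition
\ref{prop:section}(1) gives $x'=x$ on $R\cap U'$, hence on $U'$. By Proposition \ref{prop:crit}, $Z$ is a semi-flat chart along our sequence.
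The identity $\trop Z=x\circ f$ does not involve the sequence, so the same is true as $t\to0$.

Now consider the morphism of $K$-analytic spaces
\[
Z:f^{-1}(U')\to\trop^{-1}(x(U')).
\]
It is topologically proper and has no boundary, so it is proper. By Proposition \ref{prop:crit} and Lemma \ref{lem:poly}, the form
$\bigwedge_id\log Z_i$ has Fubini--Study norm at least $e^{-Cs}$ on $X_\nu$ near compact subsets of $U'$. So it has no zero in $f^{-1}(U')$. Thus
$Z$ is finite \'etale, and its degree is constant because the target is connected.

Over a neighborhood of $a$ we have $f=\ret$, and $Z_i=z_i(1+h_i)$ with $|h_i|<1$ by Proposition \ref{prop:section}(3). Such a map is an
isomorphism, by successive approximation. So the degree is one, and $Z$ is an affinoid torus chart for $f$. By \cite[\S4.1]{KS}, the map $x$ is
an integral affine chart for the non-archimedean structure. It is also one for the collapse.
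\end{proof}

\subsection{From affinoid tori to smooth metrics}

\begin{proof}[Proof of $(3)\Rightarrow(1)$ and $(2)\Rightarrow(1)$ in Theorem \ref{main}]
The first implication is part of Proposition \ref{prop:crit}. For the second, let $Z:f^{-1}(U)\cong\trop^{-1}(V)$ be a chart at $b$, with
$\trop Z=x\circ f$. The $Z_i$ are only analytic functions over $K$, so we must replace them by holomorphic functions on $X_\nu$.

Cover the preimage of a compact neighborhood of $b$ by the interiors of finitely many affinoid domains $W_\alpha\subset f^{-1}(U)$, in each of
which rational functions over $K_0$ are dense. Fix a subordinate partition of unity $\rho_\alpha$ on a hybrid neighborhood of this preimage. We
build it from smooth functions of finitely many quantities $s^{-1}\log(\text{ratio of two Fubini--Study norms})$. Its first two derivatives are
then bounded by $e^{Cs}$. By Lemma \ref{lem:poly}, it does not matter whether such bounds refer to $\omega_\nu$ or to $\omega_\FS$.

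Choose rational functions $Z_{i\alpha}$ with $|Z_{i\alpha}/Z_i-1|\le e^{-N}$ on $W_\alpha$. The constants $C$ below do not depend on $N$.
Derivations of an affinoid algebra are bounded. So on overlaps in $X_\nu$, for large $\nu$, the functions $Z_{i\alpha}/Z_{i\beta}-1$ and their
differentials are at most $e^{(C-N)s}$. The formula
\[
\hat Z_i=Z_{i\beta}\exp\textstyle\sum_\alpha\rho_\alpha\log(Z_{i\alpha}/Z_{i\beta})
\]
does not depend on $\beta$. It defines smooth functions without zeros, and
\[
|\bar\partial\log\hat Z_i|+\big|dd^c\log|\hat Z_i|\big|\le e^{(C-N)s},\qquad
\Log_\nu\hat Z\to x\ \text{ uniformly}.
\]

The forms $d\log Z_i$ are a frame of the cotangent bundle. So for $N$ large, the function $\varrho=|\Log_\nu\hat Z-x(b)|^2$ satisfies
$dd^c\varrho\ge e^{-Cs}\omega_\nu$. For small $\delta$ the domain $\{\varrho<\delta\}$ is therefore Stein. H\"ormander's estimate with weight
$\varrho$ gives $\tau_i$ on this domain with
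\[
\bar\partial\tau_i=\bar\partial\log\hat Z_i,\qquad\|\tau_i\|_{L^2(\mu_\nu)}\le e^{(C-N)s}.
\]
Take $N>C$. The functions $Z_{i,\nu}=\hat Z_ie^{-\tau_i}$ are holomorphic and have no zeros. The harmonic maps $\Log_\nu Z_\nu$ converge to $x$ in
$L^2$, hence locally uniformly by \ref{R1}. Proposition \ref{prop:crit} now shows that $b\in B^\sm$.
\end{proof}

This completes the proof of Theorem \ref{main}. Its parts (a), (b) and (c) give parts (i), (ii) and (iii) of Conjecture \ref{conj}, which proves
Theorem \ref{thmA}.

\end{document}
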